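\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\vp}{\varepsilon}
\DeclareMathOperator*{\Lim}{Lim}
\DeclareMathOperator{\Tr}{Tr}

\title[Cohomology with reflexive coefficients]{Hochschild cohomology of $C^*$-algebras\\ with reflexive coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the continuous Hochschild cohomology group $H^n(\cl A,\cl X)$ is zero for every $C^*$-algebra $\cl A$, every reflexive Banach $\cl A$-bimodule $\cl X$ and every $n\ge1$. This covers all Hilbert bimodules, the noncommutative $L^p$-spaces and the Schatten classes for $1<p<\infty$, over every von Neumann algebra. We average a cocycle along a random walk and prove a Liouville theorem for the resulting harmonic multilinear maps. The tools are the noncommutative Grothendieck inequality, a calculus of noncrossing pairings for matrix amplifications, and the double limit criterion for weak compactness.
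\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

An amenable operator algebra has no continuous Hochschild cohomology with dual coefficients. Johnson, Kadison and Ringrose, \cite{JKR}, proved this for hyperfinite von Neumann algebras and normal modules, and Haagerup, \cite{H1}, proved it for nuclear $C^*$-algebras. By work of Connes, \cite{Co}, no other $C^*$-algebra has this property. A basic problem of the subject is therefore to find the modules whose cohomology vanishes whatever the algebra.

Most attention has gone to the modules $\cl M$ and $B(H)$ of a von Neumann algebra $\cl M\subseteq B(H)$. For a long time the method was to reduce to completely bounded cocycles by means of extra structure. This was done for McDuff factors in \cite{CES}, for factors with a Cartan subalgebra in \cite{SS2}, and for factors with property $\Gamma$ by Christensen, Pop, Sinclair and Smith, \cite{CPSS}. Two recent preprints remove the extra structure. It is shown in \cite{O1} that $H^n(\cl M,\cl M)=0$ for all $\cl M$, which was the Kadison--Ringrose conjecture. Kadison's similarity problem, which is equivalent to the vanishing of $H^1(\cl A,B(H))$ for all $C^*$-algebras, is solved in \cite{O2}.

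The other natural coefficients for a von Neumann algebra are its Hilbert bimodules, its $L^p$-spaces and the Schatten classes. They are not operator bimodules, so the completely bounded theory does not apply to them. There was also a good reason to expect nonzero groups here. The bounded cohomology $H^2_b(\bb F_2,E)$ of the free group is infinite dimensional for every isometric representation on a nonzero uniformly convex space $E$, \cite{BBF}, and the nonvanishing of $H^2_b(G,\ell^2(G))$ is the basis of the rigidity theory of Monod and Shalom, \cite{MS}. The search for a nonvanishing cohomology of type ${\rm II}_1$ factors is discussed in \cite{Mo} and \cite{GP}. The relevant vanishing theorems known to us are these:
\begin{itemize}
\item[(i)] $H^n(\cl A,\cl X)=0$ for nuclear $\cl A$, reflexive $\cl X$ and $n\ge1$, \cite{H1};
\item[(ii)] $H^1(\cl A,\cl X)=0$ for arbitrary $\cl A$ and reflexive $\cl X$, by the Ryll-Nardzewski fixed point theorem, \cite{J};
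\item[(iii)] further results in degree one, for the compact operators, \cite{JP}, \cite{P1}, for smooth bimodules, \cite{GP}, and for continuous $L^2$-cohomology, \cite{PV}.
\end{itemize}
For $\cl M=VN(\bb F_2)$ and $n\ge2$ we know of no earlier answer, even when $\cl X$ is $L^2(\cl M)$ or the space of Hilbert--Schmidt operators on it. We settle the question for all reflexive modules at once.

\begin{maintheorem}
If $\cl A$ is a $C^*$-algebra and $\cl X$ is a reflexive Banach $\cl A$-bimodule, then
\[
H^n(\cl A,\cl X)=0,\qquad n\ge1.
\]
\end{maintheorem}

This is Theorem~\ref{thm7.1}. An equivalent form, Corollary~\ref{cor7.2}, extends the Ryll-Nardzewski argument to all degrees: a cocycle with values in any bimodule is a coboundary as soon as the two-sided orbit of its values is relatively weakly compact. By the results quoted above, ``reflexive'' cannot be replaced by ``dual'', and $\cl A$ cannot be replaced by $\ell^1(\bb F_2)$.

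The difficulty lies in the type ${\rm II}_1$ summand of $\cl A^{**}$. We average a cocycle along a random walk on the unitary group, and obtain a cohomologous one that is harmonic between any two consecutive variables. We then show, by induction on the degree, that a harmonic cochain must have the form $x_1\cdots x_n\xi$ with $\xi$ central. The third section computes the effect of inserting a long step $g$ of the walk at one place and $g^*$ at another. In the fourth we combine many such steps into a unitary of semicircular type, which can be inserted into all the variables simultaneously. In the fifth we evaluate a matrix amplification of the cochain on a long word in these unitaries. The value is a single vector which, seen from any point of the word, displays the same expression in the cochain. Reflexivity forces that expression to be trivial. The sixth section recovers the cochain from it, and the seventh treats general $C^*$-algebras.

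Several ideas are borrowed. Grothendieck's inequality and matrix amplification are the tools of \cite{CPSS}. Harmonic averaging over a ${\rm II}_1$ factor is due to Das and Peterson, \cite{DP}; see \cite{Z} for recent applications. Their double ergodicity theorem, and those of \cite{BM} and \cite{K} for groups, are the models for the case $n=1$ of our Liouville theorem. To the best of our knowledge \cite{O1} also proceeds by a random walk and a Liouville theorem, for maps into the algebra itself. Our measure is constructed as in \cite{KV} and \cite{HK}. The use of asymptotically free unitaries goes back to Popa, \cite{P1}, \cite{P2}, and the pairing expansion is the standard one of free probability, \cite{NS}. No result of \cite{O1} or \cite{O2} is used below.

\section{Preliminaries}\label{sec2}

Let $\cl X$ be a Banach bimodule over a $C^*$-algebra $\cl A$. After renorming, we may assume that contractions act as contractions on each side. An $n$-cochain is a bounded $n$-linear map $\phi\colon\cl A^n\to\cl X$, a $0$-cochain is an element of $\cl X$, and
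\begin{align*}
\partial\phi(x_1,\ldots,x_{n+1})={}&x_1\phi(x_2,\ldots,x_{n+1})+\sum_{i=1}^n(-1)^i\phi(x_1,\ldots,x_ix_{i+1},\ldots,x_{n+1})\\
&+(-1)^{n+1}\phi(x_1,\ldots,x_n)x_{n+1}.
\end{align*}
The cohomology groups of this complex are the $H^n(\cl A,\cl X)$. We write $\cl X^c$ for the space of central vectors, those $\xi$ with $a\xi=\xi a$ for all $a$. A functional $\zeta\in\cl X^*$ is central if $\langle ax,\zeta\rangle=\langle xa,\zeta\rangle$ for all $a$ and $x$. For any $\zeta\in\cl X^*$ we define $\zeta a$ by $\langle x,\zeta a\rangle=\langle ax,\zeta\rangle$.

We need two inequalities. By Haagerup's form of the Grothendieck inequality, \cite{H2}, for each bounded bilinear form $\beta$ on $\cl A$ there are states $f_1,f_2,h_1,h_2$ with
\begin{equation}\label{eq2.1}
|\beta(x,y)|\le\|\beta\|\,(f_1(xx^*)+f_2(x^*x))^{1/2}(h_1(y^*y)+h_2(yy^*))^{1/2}.
\end{equation}
By a theorem of Jarchow, \cite{Ja}, for each weakly compact operator $L$ on $\cl A$ there are a state $\sigma$ and constants $C_\vp$ with
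\begin{equation}\label{eq2.2}
\|Lx\|\le\vp\|x\|+C_\vp\,\sigma(x^*x+xx^*)^{1/2},\qquad x\in\cl A,\quad \vp>0.
\end{equation}
If $\cl X$ is reflexive, then bounded $\cl X$-valued martingales converge almost surely and in $L^2$, and $L^2(\Omega,\cl X)$ is reflexive with dual $L^2(\Omega,\cl X^*)$, \cite{DU}. Fix a free ultrafilter $\omega$ on $\bb N$. Limits along ultrafilters in a reflexive space are taken weakly. For bounded families they commute with averaging over a countably supported probability measure.

Suppose that $\cl A$ and $\cl X$ are unital. An $n$-cochain $\phi$ is determined by its homogeneous form
\begin{equation}\label{eq2.3}
c(t_0,\ldots,t_n)=t_0^*\phi(t_0t_1^*,\ldots,t_{n-1}t_n^*)t_n,\qquad t_i\ \text{unitary}.
\end{equation}
It satisfies $c(t_0w,\ldots,t_nw)=w^*c(t_0,\ldots,t_n)w$, and $\partial$ becomes the alternating sum over omitted variables. For a countably supported probability measure $\nu$ on the unitary group, put
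\[
P_\nu\phi(x_1,\ldots,x_n)=\int g_0^*\phi(g_0x_1g_1^*,\ldots,g_{n-1}x_ng_n^*)g_n\,d\nu(g_0)\cdots d\nu(g_n).
\]

\begin{lemma}\label{lem2.1}
If $\phi$ is an $n$-cocycle, $n\ge1$, then $\phi-P_\nu\phi=\partial\psi$ with $\|\psi\|\le n\|\phi\|$.
\end{lemma}

\begin{proof}
Let $\psi(x_1,\ldots,x_{n-1})$ be the integral of
\[
\sum_{i=0}^{n-1}(-1)^ig_0^*\phi(g_0x_1g_1^*,\ldots,g_{i-1}x_ig_i^*,g_i,x_{i+1},\ldots,x_{n-1}).
\]
Its homogeneous form is the integral of $\sum_i(-1)^ic(g_0t_0,\ldots,g_it_i,t_i,\ldots,t_{n-1})$. This is the usual prism operator joining $c(t_0,\ldots,t_n)$ to $c(g_0t_0,\ldots,g_nt_n)$. The identity therefore holds on unitaries, and so everywhere.
\end{proof}

We next choose the random walk. Write $D_\nu b=\int g^*bg\,d\nu(g)$.

\begin{lemma}\label{lem2.2}
Let $\cl M$ be a type ${\rm II}_1$ von Neumann algebra with center $Z(\cl M)$ and center-valued trace $T$, and let $F\subseteq\cl M$ be finite. There are a countable group $G$ of unitaries in $\cl M$ and a symmetric probability measure $\mu$ with support $G$ such that $\cl B=C^*(G)$ has the following properties.
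\begin{itemize}
\item[(i)] $\cl B$ contains $F$ and a unital copy of $\bb M_{2^k}$ for each $k$, and $T$ maps $\cl B$ into $\cl Z=\cl B\cap Z(\cl M)$.
\item[(ii)] $\|D_\mu^Nb-T(b)\|\to0$ as $N\to\infty$, for each $b\in\cl B$.
\end{itemize}
\end{lemma}

\begin{proof}
By the Dixmier approximation theorem, \cite{Di}, for each finite set $F'\subseteq\cl M$ and each $\vp>0$ there is a finitely supported $\nu$ with $\|D_\nu b-T(b)\|<\vp$ for $b\in F'$. Further averaging preserves this estimate, so $\nu$ can be taken symmetric. By closing off countably many times we find a countable group $G=\{b_1,b_2,\ldots\}$ which satisfies (i), and for which $\nu$ can be supported in $G$ whenever $F'\subseteq G$.

Choose inductively finitely supported symmetric measures $\mu_k$ on $G$, with $\mu_k(b_k)>0$, such that $\|D_{\mu_k}b-T(b)\|<1/k$ for $b\in F_k$. Here $F_k$ consists of the elements $w^*b_iw$, where $i\le k$ and $w$ is a product of at most $k2^k$ elements from the supports of $\mu_1,\ldots,\mu_{k-1}$. The sets $F_k$ increase. Put $\mu=\sum2^{-k}\mu_k$, and expand $D_\mu^Nb_i$ for $i\le k$ and $N\ge k2^k$. Apart from terms of total weight at most $e^{-k}$, one of the first $k2^k$ factors to act has index at least $k$. The first such factor acts on a convex combination of conjugates of $b_i$ that lie in $F_k$. Hence $\|D_\mu^Nb_i-T(b_i)\|\le1/k+2e^{-k}$.
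\end{proof}

Until the last section we fix $\cl B$, $G$ and $\mu$ as in this lemma, and all modules are reflexive unital $\cl B$-bimodules. For a bounded function $F$ on $G$, let
\[
\nu_N=\frac1N\sum_{k=1}^N\mu^{*k},\qquad \Lim_gF(g)=\lim_{N\to\omega}\int F\,d\nu_N.
\]
This limit is unchanged if $F(g)$ is replaced by $F(g^*)$, by $\int F(gs)\,d\mu(s)$ or by $\int F(sg)\,d\mu(s)$.

\begin{lemma}\label{lem2.3}
Let $b\in\cl B$, let $\sigma$ be a state on $\cl Z$ and let $\zeta\in\cl X^*$. Then
\[
\Lim_g\sigma(|T(bg)|^2)=0,\qquad\Lim_g\|\zeta T(bg)\|=0.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a character of $\cl Z$, and let $\pi$ be the GNS representation of $\chi\circ T$. Then $|\chi T(bg)|^2$ is a coefficient of $\pi\otimes\bar\pi$. This representation of $G$ has no nonzero invariant vector, because $\cl B$ has no finite dimensional representation. By the mean ergodic theorem, $\int|\chi T(bg)|^2d\nu_N\to0$ as $N\to\infty$. Dominated convergence over $\chi$ gives the first assertion. The second follows by applying (\ref{eq2.2}) to the map $z\mapsto\zeta z$ on $\cl Z$.
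\end{proof}

\section{Harmonic cochains}\label{sec3}

To an $n$-cochain $\phi$ we attach the map
\[
\Phi(x_0,\ldots,x_{n+1})=x_0\phi(x_1,\ldots,x_n)x_{n+1}.
\]
We call $\phi$ \emph{harmonic} if
\begin{equation}\label{eq3.1}
\int\Phi(\ldots,x_is^*,sx_{i+1},\ldots)\,d\mu(s)=\Phi(\ldots,x_i,x_{i+1},\ldots),\qquad0\le i\le n.
\end{equation}
Equivalently, $c(t_0,\ldots,t_n)$ is unchanged when any one $t_i$ is replaced by $st_i$ and $s$ is averaged over $\mu$. Our aim, reached in Theorem~\ref{thm6.2}, is the following statement.

\medskip
\noindent$(L_n)$\quad\emph{For every module $\cl X$, each harmonic $n$-cochain has the form $x_1\cdots x_n\xi$ with $\xi\in\cl X^c$.}
\medskip

Let $s_1,s_2,\ldots$ be independent with law $\mu$, and put $w_N=s_N\cdots s_1$.

\begin{lemma}\label{lem3.1}
The statement $(L_0)$ holds. The map $E(x)=\Lim_gg^*xg$ is a projection of $\cl X$ onto $\cl X^c$, and $E(b\xi)=T(b)\xi$ for $b\in\cl B$ and $\xi\in\cl X^c$. The functional $\zeta\circ E$ is central for every $\zeta\in\cl X^*$.
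\end{lemma}

\begin{proof}
If $x=\int s^*xs\,d\mu(s)$, then $w_N^*xw_N$ is a bounded martingale, so it converges. The norms $\|s_{N+1}^*xs_{N+1}-x\|$ of its increments are identically distributed, so they are zero. Thus $x$ is central. Applying this to $E(x)\in\cl X$ and to $\zeta\circ E\in\cl X^*$ shows that both are central. The formula for $E(b\xi)$ follows from Lemma~\ref{lem2.2}(ii).
\end{proof}

\begin{lemma}\label{lem3.2}
Let $\beta$ be a bounded bilinear form on $\cl B$ with $\int\beta(xs^*,sy)\,d\mu(s)=\beta(x,y)$ for all $x,y$. Then
\begin{equation}\label{eq3.2}
\Lim_g\beta(ag^*b,a'gb')=\beta(aT(ba'),b'),\qquad a,b,a',b'\in\cl B.
\end{equation}
In particular $\beta(xz,y)=\beta(x,zy)$ for $z\in\cl Z$.
\end{lemma}

\begin{proof}
Apply (\ref{eq2.1}) to $\beta(xw_N^*,w_Ny)$, take expectations and let $N\to\infty$. By Lemma~\ref{lem2.2}(ii),
\[
|\beta(x,y)|\le\|\beta\|f(xx^*)^{1/2}h(y^*y)^{1/2},\qquad f=f_1+f_2\circ T,\quad h=h_1+h_2\circ T.
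\]
So $\beta(x,y)=\langle Qy\xi,x^*\eta\rangle$, where $\xi$ and $\eta$ are the cyclic vectors of the GNS representations of $h$ and $f$, and $Q$ is a bounded operator. The hypothesis says that $\int s^*Qs\,d\mu(s)=Q$. Hence $m_N=w_N^*Qw_Nb'\xi$ is a bounded Hilbert space valued martingale with mean $Qb'\xi$.

We may assume that $a'\in G$. Then
\[
\bb E\|Qa'w_Nb'\xi-a'w_Nm_N\|^2\le\mu(a')^{-1}\,\bb E\|m_{N+1}-m_N\|^2\longrightarrow0.
\]
Since $(m_N)$ converges in $L^2$, it follows that
\[
\bb E\,\beta(aw_N^*b,a'w_Nb')-\bb E\langle w_N^*ba'w_Nm_L,a^*\eta\rangle
\]
tends to $0$ as $L\to\infty$, uniformly in $N\ge L$. Conditionally on $s_1,\ldots,s_L$, the mean of $w_N^*ba'w_N$ is $w_L^*D_\mu^{N-L}(ba')w_L$, and this tends in norm to $T(ba')$ as $N\to\infty$. So for each $L$ the second expectation converges to $\langle T(ba')Qb'\xi,a^*\eta\rangle$. This proves (\ref{eq3.2}). For the last assertion, take $b=1$ and $a'=z$.
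\end{proof}

Lemma~\ref{lem3.2} applies to any two consecutive variables of $\Phi$ when $\phi$ is harmonic. In particular, elements of $\cl Z$ can be moved freely between the variables. For variables that are further apart we use induction.

\begin{lemma}\label{lem3.3}
Let $n\ge1$, assume $(L_{n'})$ for all $n'<n$, and let $\phi$ be a harmonic $n$-cochain. If $0\le i$ and $i+2\le j\le n+1$, then
\begin{align*}
&\Lim_g\Phi(x_0,\ldots,x_{i-1},ag^*b,x_{i+1},\ldots,x_{j-1},a'gb',x_{j+1},\ldots,x_{n+1})\\
&\qquad=x_0\cdots x_{i-1}ab'x_{j+1}\cdots x_{n+1}\,\xi,
\end{align*}
where $\xi\in\cl X^c$ is a bounded multilinear function of $b,x_{i+1},\ldots,x_{j-1},a'$.
\end{lemma}

\begin{proof}
Fix $b,x_{i+1},\ldots,x_{j-1},a'$. As a function of $x_0,\ldots,x_{i-1},a,b',x_{j+1},\ldots,x_{n+1}$, the limit is the map attached to a cochain of degree $n-(j-i-1)<n$. This cochain is harmonic. Between $a$ and $b'$ this follows from the invariance of $\Lim_g$ under averaging $gs$ over $s$, and at the other places it is inherited from $\phi$. Now apply the hypothesis. The vector $\xi$ is the value obtained when the outer variables all equal $1$.
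\end{proof}

It will suffice to treat two kinds of module. We say that $\cl X$ is of the \emph{first kind} if $\cl X^c=0$. We say that it is of the \emph{second kind} if the functionals $\zeta y$, with $\zeta$ central and $y\in\cl B$, separate its points. If $\zeta$ and $\xi$ are central, then $\zeta=\zeta\circ E$, so
\begin{equation}\label{eq3.3}
|\langle b\xi,\zeta y\rangle|=|\langle T(yb)\xi,\zeta\rangle|\le\|\xi\|\,\|\zeta T(yb)\|.
\end{equation}
By Lemma~\ref{lem2.3}, a module of either kind therefore satisfies
\begin{equation}\label{eq3.4}
\Lim_gagb\,\xi(g)=0\quad\text{for all }a,b\in\cl B\text{ and all bounded }\xi\colon G\to\cl X^c.
\end{equation}

\section{Unitaries of semicircular type}\label{sec4}

In this section and the next, $n\ge1$, we assume $(L_{n'})$ for $n'<n$, the module $\cl X$ is of the first or second kind, and $\phi$ is a harmonic $n$-cochain with values in $\cl X$. Put $d=n+1$. The amplification of $\phi$ to $\bb M_d(\cl B)$ is defined by the rule for matrix multiplication, and takes values in $\bb M_d(\cl X)$. We keep the letters $\Phi$ and $c$ for its two associated forms, identify $b\in\cl B$ with $b\otimes1$, and apply $T$ entrywise. The formulas of Section~\ref{sec3} then remain valid with matrix coefficients. Since $d$ is fixed, no complete boundedness is involved.

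Let $\lambda$ be the standard semicircle law. Its Fourier transform is the Bessel function $J_1(2\theta)/\theta$, so we may fix $\theta>0$ with
\begin{equation}\label{eq4.1}
\int e^{i\theta t}\,d\lambda(t)=0.
\end{equation}
For $g_1,\ldots,g_m\in G$, and independent $\gamma_1,\ldots,\gamma_m$ uniform on $\{\pm1,\pm i\}$, put
\[
S=(2m)^{-1/2}\sum_{l=1}^m(\gamma_lg_l+\bar\gamma_lg_l^*),\qquad u=e^{i\theta S},
\]
and define
\[
\Lim_uF(u)=\lim_{m\to\omega}\Lim_{g_1}\cdots\Lim_{g_m}\bb E_\gamma F(u).
\]
This is a limit, along an ultrafilter, of averages over countably supported laws on the unitary group of $\cl B$. Each of these laws is invariant under $u\mapsto u^*$.

Suppose that $F(u)$ is obtained by inserting $u$ or $u^*$ at finitely many places in a bounded multilinear map. Expand the exponentials. After averaging over $\gamma$, only patterns in which each index $l$ occurs an even number of times survive. A product containing $2r$ copies of $S$ is therefore bounded by a constant times $2^r(2r-1)!!$, uniformly in $m$ and the $g_l$. So the series converges absolutely and the limit can be taken term by term. Patterns in which some index occurs more than twice have total weight $O(1/m)$. In the other patterns the $2r$ positions are divided into pairs, which we call \emph{arcs}. Each arc carries its own variable, as $g$ at one end and $g^*$ at the other, and by symmetry it does not matter which end is which. Thus the limit of a product of copies of $S$ is a sum over all pairings. The term of a pairing is the average, over the orderings of its arcs, of the corresponding iterated limit.

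We evaluate such a term by taking the limits one arc at a time. The intermediate expressions consist of a value of $\Phi$ and some central factors of the form $T(\cdot)$. Call an arc \emph{long} if its ends lie in variables $x_i$ and $x_j$ of $\Phi$ with $|i-j|\ge2$. The following rules cover all cases.
\begin{itemize}
\item[(a)] If both ends lie in one variable or in one trace, the arc and the product $b$ that it encloses are replaced by $T(b)$. This is Lemma~\ref{lem2.2}(ii).
\item[(b)] The same holds if the ends lie in consecutive variables, by Lemma~\ref{lem3.2}.
\item[(c)] If some trace contains exactly one end, the limit is zero. This is Lemma~\ref{lem2.3}, since central factors can be moved into $x_0$.
\item[(d)] A long arc is evaluated by Lemma~\ref{lem3.3}.
\end{itemize}
In particular, a pairing without long arcs gives zero if two of its arcs cross. We also recall that the number of noncrossing pairings of $r$ points is the $r^{\rm th}$ moment of $\lambda$. So, by (\ref{eq4.1}), the noncrossing pairings of a single occurrence of $u$ or $u^*$ with itself have total weight zero.

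\begin{lemma}\label{lem4.1}
For $a,b\in\cl B$ and any state $\sigma$ on $\cl Z$,
\begin{equation}\label{eq4.2}
\Lim_u\sigma\bigl(|T(bu^*au)-T(b)T(a)|^2\bigr)=0.
\end{equation}
If $k,k'\in\bb M_d(\cl B)$ are unitary and $\rho(u)\in\bb M_d(\cl X^c)$ is bounded, then
\[
\Lim_u(k'uk)^*\rho(u)(k'uk)=k^*\rho'k,
\]
where $\rho'\in\bb M_d(\cl X^c)$ and $\|\rho'\|\le C_d\sup\|\rho(u)\|$.
\end{lemma}

\begin{proof}
We may assume that $T(a)=0$. Expand the product of $T(bu^*au)$ and its adjoint. By (c), only pairings that stay within each of the two traces, and are noncrossing, contribute. Those with an arc joining $u^*$ to $u$ in the first trace produce the factor $T(a)=0$. The others pair this occurrence of $u$ with itself, and have sum zero. This proves (\ref{eq4.2}).

The second assertion is empty for modules of the first kind. In general, each entry of the matrix is a sum of terms $bu^*aub'\xi(u)$ with $\xi(u)$ central. For a module of the second kind, (\ref{eq3.3}), (\ref{eq2.2}) and (\ref{eq4.2}) allow us to replace $u^*au$ by $T(a)$ in the limit. This gives the stated form.
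\end{proof}

Let $I\subseteq\{0,\ldots,n\}$. We call $I$ \emph{separated} if it contains no two consecutive integers. An integer $i\in\{0,\ldots,n+1\}$ is a \emph{boundary index} if exactly one of $i-1$ and $i$ lies in $I$. A set $J\subseteq\{0,\ldots,n\}$ is a \emph{cover} of $I$ if $\bigcup_{i\in J}\{i,i+1\}$ is exactly the set of boundary indices. A separated set is a cover of itself. Every cover $J$ of $I$ has the following properties.
\begin{itemize}
\item[(C1)] If $I\ne\emptyset$, then $\min I\in J$.
\item[(C2)] If $J\subseteq I$, then $J=I$ and $I$ is separated.
\item[(C3)] If $I$ is separated and $J\ne I$, then $J$ contains two consecutive integers.
\end{itemize}
Indeed, $\min I$ is the least boundary index, which gives (C1). If $J\subseteq I$, then both endpoints of each maximal interval of $I$ lie in $J$, and elements of $J\cap I$ have no neighbors in $I$. This gives (C2). For (C3), let $i$ be the least element of $J\setminus I$. Then $i-1\in I$ and $i-2\notin I\cup J$, so the boundary index $i-1$ can only be covered by having $i-1\in J$.

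\begin{proposition}\label{pro4.2}
There are numbers $\kappa(I,J)$, defined for the covers $J$ of $I$, with $\kappa(I,I)=1$ when $I$ is separated, such that the following holds. Let $k$, $h_i$ $(i\in I)$ and $t_i$ $(i\notin I)$ be fixed unitaries in $\bb M_d(\cl B)$, and put $t_i=h_iuk$ for $i\in I$. Then
\begin{equation}\label{eq4.3}
\Lim_uc(t_0,\ldots,t_n)=\sum_J\kappa(I,J)\,c(t_0^J,\ldots,t_n^J)+k^*\rho k,
\end{equation}
where $\rho\in\bb M_d(\cl X^c)$ is bounded independently of the unitaries, and
\[
t_i^J=k\quad(i\in J),\qquad t_i^J=h_ik\quad(i\in I\setminus J),\qquad t_i^J=t_i\quad(i\notin I\cup J).
\]
\end{proposition}

\begin{proof}
Put $t_{-1}=t_{n+1}=1$ and $x_i=t_{i-1}t_i^*$, so that $c(t_0,\ldots,t_n)=\Phi(x_0,\ldots,x_{n+1})$. The variable $x_i$ involves $u$ exactly when $i$ is a boundary index, and it then equals $t_{i-1}k^*u^*h_i^*$ or $h_{i-1}ukt_i^*$. Suppose that $I\ne\emptyset$, and read the variables from left to right. The coefficients before the first occurrence of $u^{\pm1}$ have product $k^*$. Those between two successive occurrences have product $1$, and those after the last have product $k$.

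Consider a noncrossing pairing without long arcs, and let $J$ be the set of those $i$ for which some arc joins $x_i$ to $x_{i+1}$. In whatever order we apply (a) and (b), the effect is to delete all copies of $S$, together with the coefficients enclosed by an arc. All the resulting traces equal $1$. The variable $x_i$ becomes $t_{i-1}^J(t_i^J)^*$, so the value is $c(t_0^J,\ldots,t_n^J)$. Let $\kappa(I,J)$ be the total weight of the pairings with a given $J$. It is a product over the blocks of variables linked by $J$. A block consisting of one boundary index contributes zero, so only covers occur. If $J=I$ is separated, every block consists of one $u^*$ and one $u$, and contributes
\[
\int e^{-i\theta t}e^{i\theta t}\,d\lambda(t)-\Bigl|\int e^{i\theta t}\,d\lambda(t)\Bigr|^2=1.
\]

It remains to consider a pairing with a long arc. Either it gives zero by (c), or at some point we apply (d). The expression is then $k^*w\rho k$, where $w$ is a word in the variables of the remaining arcs, and $\rho\in\bb M_d(\cl X^c)$ absorbs all the traces and may depend on those variables. A remaining arc with no end in $w$ preserves this form. One with both ends in $w$ shortens $w$, by (a). One with exactly one end in $w$ gives zero, by (\ref{eq3.4}). So the final value lies in $k^*\bb M_d(\cl X^c)k$. The bound on $\rho$ follows from the absolute convergence of the expansion.
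\end{proof}

\section{Long words}\label{sec5}

Fix a unitary $R\in\bb M_d(\cl B)$. For unitaries $u_1,u_2,\ldots$ in $\cl B$, put
\[
W_0=1,\qquad W_l=u_lRW_{l-1},\qquad z_N=c(1,W_N,1,W_N,\ldots),
\]
where $W_N$ occupies the positions with odd index. We examine the single vector $z_N$ from each point $W_j$ of the word, by forming
\begin{equation}\label{eq5.1}
W_jz_NW_j^*=c(W_j^*,W_NW_j^*,W_j^*,W_NW_j^*,\ldots).
\end{equation}
Let
\[
G_l(j,N)=\Lim_{u_{l+1}}\Lim_{u_{l+2}}\cdots\Lim_{u_{\max(j,N)}}W_jz_NW_j^*,
\]
where no limit is taken if $l\ge\max(j,N)$. This is a function of $u_1,\ldots,u_l$.

\begin{lemma}\label{lem5.1}
There is a finitely supported family of numbers $\kappa_r$, $r\in\bb Z^{n+1}$, depending only on $n$, with the following properties. We have $\kappa_{(0,1,0,1,\ldots)}=1$, and every other $r$ in the support has two equal consecutive entries. Put
\[
\Theta(R)=\sum_r\kappa_r\,c(R^{r_0},\ldots,R^{r_n}).
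\]
If $\cl X$ is of the first kind, then
\begin{itemize}
\item[(i)] $G_l(j,N)$ is independent of $N$ for $N\ge\max(j,l)+n+2$;
\item[(ii)] $G_l(j,N)=\Theta(R)$ for $l\le j-n-1$ and $N\ge j+n+2$;
\item[(iii)] $G_{j-1}(j,N)=0$ for $j>N$.
\end{itemize}
If $\cl X$ is of the second kind, $j\ge n+1$ and $N\ge j+n+2$, then
\begin{equation}\label{eq5.2}
G_0(j,N)=\Theta(R)+\sum_{|s|\le n}R^{-s}\rho_sR^s,
\end{equation}
where the $\rho_s\in\bb M_d(\cl X^c)$ are bounded independently of $R$.
\end{lemma}

\begin{proof}
Let $N>j$, and apply Proposition~\ref{pro4.2} to (\ref{eq5.1}) for $u_N,u_{N-1},\ldots$ in turn. For the moment we ignore the remainders $k^*\rho k$, which vanish for modules of the first kind.

Suppose first that $l>j$, and put $k_l=RW_{l-1}W_j^*$. When $u_l$ is reached, each tuple present has a set $I$ of entries of the form $R^su_lk_l$, and its other entries equal $W_j^*$. The proposition produces tuples of the same form for $l-1$, with $I\cup J$ in place of $I$. If $l=j+1$, the entries in $I\cup J$ become powers of $R$. We start with $I$ equal to the separated set of odd indices. The choice $J=I$ has coefficient $1$, keeps this set, and makes the odd entries equal to $k_l$. By (C3), any other choice produces a set that is not separated. By (C2) such a set must grow strictly at each later step, so no term descends from it after $n+1$ more steps. Consequently, if $l\ge j$ and $N\ge l+n+2$, only the choice $J=I$ matters for $u_N,\ldots,u_{l+n+2}$. This proves (i) for $l\ge j$, and (i) for $l<j$ follows by taking further limits. It also shows that, for $N\ge j+n+2$, $G_j(j,N)$ is a linear combination, with coefficients depending only on $n$, of tuples whose entries are powers of $R$ or equal $W_j^*$.

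Now let $l\le j$. When $u_l$ is reached, each tuple has a set $I$ of entries equal to
\[
W_l^*R^{l-j}=W_{l-1}^*R^*u_l^*R^{l-j},
\]
and its other entries are powers of $R$. We apply the proposition to $u_l^*$, with $k=R^{l-j}$. The new set is $I\setminus J$, which is smaller than $I$ by (C1), unless $I$ is already empty. So after $u_j,\ldots,u_{j-n}$ have been treated, all the entries are powers of $R$. This defines the $\kappa_r$ and proves (ii).

If $J=I$ is chosen at every step, the result is $c(1,R,1,R,\ldots)$ with coefficient $1$. Otherwise, the first different choice is made for a separated set, and by (C3) it makes two consecutive entries equal. At each later step these two entries lie both in $I$ or both outside it. Neither can then lie in $J$, so they remain equal. This proves the assertion about the support of $\kappa$.

If $j>N$, every entry of (\ref{eq5.1}) has the form $h_iu_j^*$. The set $I=\{0,\ldots,n\}$ has no cover, since $n\ge1$, and (iii) follows.

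Finally we restore the remainders. One that arises from $u_l$, with $l>j$, has the form $k_l^*\rho k_l$, where $k_l=Ru_{l-1}R\cdots u_{j+1}R$. By Lemma~\ref{lem4.1}, the subsequent limits carry it into $R^*\bb M_d(\cl X^c)R$. One that arises from $u_l$, with $j-n\le l\le j$, already lies in $R^{j-l}\bb M_d(\cl X^c)R^{l-j}$. This gives (\ref{eq5.2}).
\end{proof}

We now bring in weak compactness. Fix unitaries $t_0,\ldots,t_n\in\cl B$. Index the rows and columns of $\bb M_d$ by $0,\ldots,n$, let $e_{pq}$ be the matrix units, and put
\[
v_p=g_pt_p,\qquad V=\sum_{p=0}^nv_p\otimes e_{pp},\qquad\Lim_V=\Lim_{g_0}\cdots\Lim_{g_n}.
\]

\begin{proposition}\label{pro5.2}
For every scalar unitary $U\in\bb M_d$,
\[
\Lim_VV^*\Theta(VUV^*)V\in\bb M_d(\cl X^c).
\]
\end{proposition}

\begin{proof}
\emph{Modules of the first kind.} We show that $\Theta(R)=0$ for every $R$. Fix $\zeta\in\bb M_d(\cl X)^*$. We choose successively countably supported laws for independent random unitaries $u_1,u_2,\ldots$, and write
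\[
f_l(j,N)=\bb E\langle G_l(j,N),\zeta\rangle.
\]
Once the first $l-1$ laws are fixed, $f_{l-1}(j,N)$ is the limit of $f_l(j,N)$ as the law of $u_l$ runs along the ultrafilter defining $\Lim_u$. So we can choose this law to ensure that
\begin{equation}\label{eq5.3}
|f_l(j,N)-f_{l-1}(j,N)|\le2^{-l}
\end{equation}
for the finitely many pairs with $j\le l+n$ and $N\le l+2n+2$. By Lemma~\ref{lem5.1}(i), the inequality then holds for $j\le l+n$ and all $N$.

Define random functionals $\zeta_j$ by $\langle x,\zeta_j\rangle=\langle W_jxW_j^*,\zeta\rangle$. Summing (\ref{eq5.3}) over $l\ge j-n$ and using Lemma~\ref{lem5.1}(ii), we get
\[
|\bb E\langle z_N,\zeta_j\rangle-\langle\Theta(R),\zeta\rangle|\le2^{n+1-j},\qquad j\ge n+1,\quad N\ge j+n+2.
\]
By (\ref{eq5.3}) with $l=j$ and Lemma~\ref{lem5.1}(iii),
\[
|\bb E\langle z_N,\zeta_j\rangle|\le2^{-j},\qquad j>N.
\]
The sequences $(z_N)$ and $(\zeta_j)$ are bounded in the reflexive space $L^2(\Omega,\bb M_d(\cl X))$ and in its dual. Both iterated limits of $\bb E\langle z_N,\zeta_j\rangle$ along $\omega$ therefore equal the pairing of their weak limits. One iterated limit is $\langle\Theta(R),\zeta\rangle$ and the other is $0$.

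\emph{Modules of the second kind.} Let $x=(x_{pq})$ be the matrix in the statement. It suffices to prove that
\begin{equation}\label{eq5.4}
\langle yx_{pq},\zeta\rangle=0\quad\text{whenever $\zeta$ is central and }T(y)=0.
\end{equation}
Indeed, writing $b=(b-T(b))+T(b)$, we then see that $x_{pq}-E(x_{pq})$ is annihilated by every $\zeta b$, and so is zero.

Fix such $\zeta$ and $y$. Apply (\ref{eq2.2}) to $b\mapsto\zeta b$. Since $\|\zeta g^*bg\|=\|\zeta b\|$, we may average over $g$, and so take the state to be a trace $\tau=\sigma\circ T$. For $Y\in\bb M_d(\cl B)$ define a functional on $\bb M_d(\cl X)$ by $\zeta_Y(z)=\sum_p\langle(Yz)_{pp},\zeta\rangle$. With new constants,
\begin{equation}\label{eq5.5}
\|\zeta_Y\|\le\vp\|Y\|+C_\vp\|Y\|_2,\qquad\zeta_Y(WzW^*)=\zeta_{W^*YW}(z),
\end{equation}
where $\|Y\|_2^2=(\Tr\otimes\tau)(Y^*Y)$ and $W$ is any unitary.

Take $R=VUV^*$ and $Y=V(y\otimes e_{qp})V^*$, so that $\zeta_Y(z)=\langle y(V^*zV)_{pq},\zeta\rangle$. Conjugation by $V$ turns a remainder term of (\ref{eq5.2}) into $U^{-s}V^*\rho_sVU^s$. The diagonal entries of $V^*\rho_sV$ are central, and its other entries have $\Lim_V$ equal to zero by (\ref{eq3.4}). Since $T(y)=0$, the remainders make no contribution, by (\ref{eq3.3}). Hence
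\[
\Lim_V\zeta_Y(G_0(j,N))=\langle yx_{pq},\zeta\rangle,\qquad j\ge n+1,\quad N\ge j+n+2.
\]
Let $L\ge1$ and $N=L+2n+2$, and average this identity over $n+1\le j\le n+L$. With $Y_j=W_j^*YW_j$ and $\bar Y=L^{-1}\sum_jY_j$, we obtain
\begin{equation}\label{eq5.6}
\langle yx_{pq},\zeta\rangle=\Lim_V\Lim_{u_1}\cdots\Lim_{u_N}\zeta_{\bar Y}(z_N).
\end{equation}
If $j<l$, then by (\ref{eq4.2}) the limit over $u_l$ of $(\Tr\otimes\tau)(Y_j^*Y_l)$ is found by replacing $u_l^*Yu_l$ with $T(Y)$. It is therefore at most $\|Y\|_2\|T(Y)\|_2$ in absolute value. Now $T(Y)=T(v_qyv_p^*)\otimes e_{qp}$ is zero if $p=q$, and $\Lim_V\|T(Y)\|_2=0$ by Lemma~\ref{lem2.3} if $p\ne q$. So the iterated limit of $\|\bar Y\|_2^2$ is at most $\|y\|^2/L$. The norm of $z_N$ is bounded by a constant $C$ depending only on $n$ and $\|\phi\|$. Then (\ref{eq5.5}) and (\ref{eq5.6}) give
\[
|\langle yx_{pq},\zeta\rangle|\le C(\vp+C_\vp L^{-1/2})\|y\|.
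\]
Letting $L\to\infty$ and then $\vp\to0$ proves (\ref{eq5.4}).
\end{proof}

\section{The separable case}\label{sec6}

We first extract the cochain from the expression $\Theta$.

\begin{lemma}\label{lem6.1}
Under the standing assumptions of Section~\ref{sec4}, $\phi(x_1,\ldots,x_n)=x_1\cdots x_n\xi$ for some $\xi\in\cl X^c$.
\end{lemma}

\begin{proof}
Fix unitaries $t_0,\ldots,t_n\in\cl B$. For $b=(b_0,\ldots,b_n)\in\{0,\ldots,n\}^{n+1}$, put
\[
\alpha_b=\Lim_Vc(v_{b_0},\ldots,v_{b_n})\in\cl X.
\]
By harmonicity, $\alpha_{(0,1,\ldots,n)}=c(t_0,\ldots,t_n)$. Every other nondecreasing $b$ has $\alpha_b\in\cl X^c$. To see this, take the limits over $g_n,g_{n-1},\ldots$ in turn. If $p$ occurs at most once in $b$, then $g_p$ disappears by harmonicity. The first $p$ reached that occurs more than once fills an interval of positions. So $g_p^*$ and $g_p$ each appear in just one variable of $\Phi$, and these two variables are not consecutive. Lemma~\ref{lem3.3} applies, and the product of the outer factors is $t_p^*t_p=1$. The limit is thus central, and it remains so under the later limits.

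From the definition of the amplification,
\[
V^*c(VU^{r_0}V^*,\ldots,VU^{r_n}V^*)V=\sum_bc(v_{b_0},\ldots,v_{b_n})\otimes\prod_{i=0}^nU^{-r_i}e_{b_ib_i}U^{r_i}.
\]
Proposition~\ref{pro5.2} therefore says that
\begin{equation}\label{eq6.1}
\sum_b\alpha_b\otimes\sum_r\kappa_r\prod_{i=0}^nU^{-r_i}e_{b_ib_i}U^{r_i}\in\bb M_d(\cl X^c)
\end{equation}
for all unitary $U$. The left side is holomorphic in $U$, so (\ref{eq6.1}) holds for all invertible $U$. Take $U=\exp(\sum_{p=1}^ne_{p-1,p})$, and look at the $(0,n)$ entry. All powers of $U$ are upper triangular with unit diagonal, so only nondecreasing $b$ contribute. Since $(U^s)_{p-1,p}=s$, the coefficient of $\alpha_{(0,1,\ldots,n)}$ is
\[
\sum_r\kappa_r\prod_{i=1}^n(r_{i-1}-r_i)=\pm1,
\]
by Lemma~\ref{lem5.1}. It follows that $c(t_0,\ldots,t_n)\in\cl X^c$. In other words, for unitaries $x_i\in\cl B$,
\[
\phi(x_1,\ldots,x_n)=x_1\cdots x_n\,\xi(x_1,\ldots,x_n),\qquad\xi(x_1,\ldots,x_n)\in\cl X^c.
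\]

It remains to show that $\xi$ does not depend on $x_i$. Fix the other variables, and define a bounded linear map by
\[
\psi(x)=(x_1\cdots x_{i-1})^*\phi(\ldots,x,\ldots)(x_{i+1}\cdots x_n)^*-x\,\xi(\ldots,1,\ldots).
\]
Then $\psi(1)=0$, and $w^*\psi(w)\in\cl X^c$ for every unitary $w$. Put $w=e^{ish}$ with $h$ self-adjoint. The coefficient of $s$ shows that $\psi$ takes its values in $\cl X^c$. The coefficient of $s^2$ then shows that $h\psi(h)\in\cl X^c$. By polarization,
\begin{equation}\label{eq6.2}
x\psi(y)+y\psi(x)\in\cl X^c,\qquad x,y\in\cl B.
\end{equation}
Choose a unitary $w\in\cl B$ with $T(w)=0$. If $\eta$ and $w\eta$ are both central, then $w\eta=E(w\eta)=0$, so $\eta=0$. Taking $x=y=w$ in (\ref{eq6.2}) gives $\psi(w)=0$, and taking $y=w$ then gives $\psi(x)=0$ for all $x$.
\end{proof}

\begin{theorem}\label{thm6.2}
The statement $(L_n)$ holds for every $n\ge0$.
\end{theorem}

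\begin{proof}
The case $n=0$ is Lemma~\ref{lem3.1}. Let $n\ge1$, assume the result in lower degrees, and let $\phi$ be a harmonic $n$-cochain with values in an arbitrary module $\cl X$. Let $\cl Y\subseteq\cl X$ be the common kernel of the functionals $\zeta y$, with $\zeta$ central and $y\in\cl B$. It is a closed sub-bimodule, and $\cl X/\cl Y$ is of the second kind. If $\xi\in\cl Y^c$, then $\langle\xi,\zeta\rangle=\langle\xi,\zeta\circ E\rangle=0$ for every $\zeta\in\cl X^*$. So $\cl Y$ is of the first kind.

By Lemma~\ref{lem6.1}, $\phi(x_1,\ldots,x_n)\equiv x_1\cdots x_n\xi$ modulo $\cl Y$, for some $\xi$ whose image in $\cl X/\cl Y$ is central. Replacing $\xi$ by $E(\xi)$, we may assume that $\xi\in\cl X^c$. Then $\phi(x_1,\ldots,x_n)-x_1\cdots x_n\xi$ is a harmonic cochain with values in $\cl Y$, and it is zero by Lemma~\ref{lem6.1} again.
\end{proof}

\begin{corollary}\label{cor6.3}
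Every $n$-cocycle $\phi\colon\cl B^n\to\cl X$, $n\ge1$, has the form $\partial\psi$ with $\|\psi\|\le(n+1)\|\phi\|$.
\end{corollary}

\begin{proof}
Let $\phi'$ be the pointwise limit of $P_{\nu_N}\phi$ along $\omega$. It is harmonic, because $\|\nu_N*\mu-\nu_N\|\le2/N$. Taking limits in Lemma~\ref{lem2.1} gives $\phi-\phi'=\partial\psi_1$ with $\|\psi_1\|\le n\|\phi\|$. By Theorem~\ref{thm6.2}, $\phi'(x_1,\ldots,x_n)=x_1\cdots x_n\xi$, with $\xi$ central and $\|\xi\|\le\|\phi\|$. If $n$ is odd, the equation $\partial\phi'=0$ forces $\xi=0$. If $n$ is even, $\phi'$ is the coboundary of $x_1\cdots x_{n-1}\xi$.
\end{proof}

\section{The general case}\label{sec7}

We use the following facts from \cite{JKR}; see also \cite[Chapter 3]{SS1}. Let $\cl X$ be a dual normal bimodule over $\cl M=\cl A^{**}$. Every cocycle on $\cl A$ with values in $\cl X$ extends to a cocycle on $\cl M$. If $\cl N\subseteq\cl M$ is a unital von Neumann subalgebra generated by an increasing net of finite dimensional subalgebras, then every cocycle on $\cl M$ is cohomologous to one that is separately normal and $\cl N$-multimodular. The last condition means that elements of $\cl N$ can be moved between consecutive variables of $\Phi$.

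\begin{theorem}\label{thm7.1}
If $\cl A$ is a $C^*$-algebra and $\cl X$ is a reflexive Banach $\cl A$-bimodule, then $H^n(\cl A,\cl X)=0$ for all $n\ge1$.
\end{theorem}

\begin{proof}
Since $\cl X$ is reflexive, the two actions extend to commuting normal actions of $\cl M=\cl A^{**}$. So it suffices to show that $H^n(\cl M,\cl X)=0$. We may assume that $\cl X$ is unital. Indeed, $\cl X$ is the direct sum of $1\cl X1$ and modules on which one of the actions is zero, and the latter have no cohomology over a unital algebra, \cite{J}.

Write $\cl M=\cl M_1\oplus\cl M_2\oplus\cl M_3$, where the summands are respectively finite of type I, of type ${\rm II}_1$, and properly infinite. Let $1_i$ be the unit of $\cl M_i$. Choose a unital copy of $B(\ell^2)$ in $\cl M_3$, with matrix units $e_{kl}$, and put $\cl N=\cl M_1\oplus\bb C1_2\oplus B(\ell^2)$. We need only consider a separately normal $\cl N$-multimodular cocycle. Such a cocycle is the direct sum of three cocycles $\phi_i\colon\cl M_i^n\to1_i\cl X1_i$.

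By multimodularity, $\phi_1(x_1,\ldots,x_n)=x_1\cdots x_n\xi$ with $\xi$ central. It is a coboundary, as in the proof of Corollary~\ref{cor6.3}.

Next let $x_1,\ldots,x_n$ be contractions in $e_{11}\cl M_3e_{11}$, and put $z=\phi_3(x_1,\ldots,x_n)$. For scalars $\lambda_1,\ldots,\lambda_m$, multimodularity gives
\[
\phi_3\Bigl(\sum_{k=1}^m\lambda_ke_{k1}x_1e_{1k},\sum_{k=1}^me_{k1}x_2e_{1k},\ldots,\sum_{k=1}^me_{k1}x_ne_{1k}\Bigr)=\sum_{k=1}^m\lambda_ke_{k1}ze_{1k}.
\]
The norm of this vector lies between $\|z\|\max|\lambda_k|$ and $\|\phi_3\|\max|\lambda_k|$. A reflexive space contains no copy of $c_0$, so $z=0$. Multimodularity and separate normality now give $\phi_3=0$.

Finally, for each finite set $F\subseteq\cl M_2$, let $\cl B_F$ be an algebra provided by Lemma~\ref{lem2.2}. By Corollary~\ref{cor6.3}, the restriction of $\phi_2$ to $\cl B_F$ equals $\partial\psi_F$, with $\|\psi_F\|\le(n+1)\|\phi_2\|$. Take a cofinal ultrafilter on the finite subsets of $\cl M_2$. Each fixed tuple eventually lies in $\cl B_F$, so the $\psi_F$ have a pointwise weak limit $\psi$. This is a bounded multilinear map on $\cl M_2$, and $\partial\psi=\phi_2$.
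\end{proof}

\begin{corollary}\label{cor7.2}
Let $\cl X$ be any Banach bimodule over a $C^*$-algebra $\cl A$, and let $\phi\colon\cl A^n\to\cl X$ be a cocycle, $n\ge1$. Suppose that the set of all $a\phi(x_1,\ldots,x_n)b$, with the $x_i$ in the unit ball of $\cl A$ and $a,b$ in the unit ball of its unitization, is relatively weakly compact. Then $\phi$ is a coboundary.
\end{corollary}

\begin{proof}
Let $K$ be the closed absolutely convex hull of this set, which is weakly compact, and let $B$ be the unit ball of $\cl X$. Let $\|\cdot\|_k$ be the gauge of $2^kK+2^{-k}B$. By \cite{DFJP}, the space $\cl Y$ of vectors with $\sum_k\|x\|_k^2<\infty$ is reflexive, embeds continuously in $\cl X$, and contains $K$ as a bounded set. Multiplication by a contraction on either side preserves $K$ and $B$, so $\cl Y$ is a Banach bimodule. Apply Theorem~\ref{thm7.1} to $\phi$ as a $\cl Y$-valued cocycle.
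\end{proof}

\begin{corollary}\label{cor7.3}
Let $\cl M\subseteq B(H)$ be a von Neumann algebra, let $1<p<\infty$, and let $\cl H$ be a Hilbert $\cl M$-bimodule. Then
\[
H^n(\cl M,\cl H)=H^n(\cl M,L^p(\cl M))=H^n(\cl M,S_p(H))=0,\qquad n\ge1,
\]
where $S_p(H)$ is the Schatten class.
\end{corollary}

\begin{proof}
All three modules are reflexive.
\end{proof}

\begin{remark}\label{rem7.4}
For the conjugation action of $\bb F_2$, the diagonal operators form a complemented copy of $\ell^2(\bb F_2)$ in $S_2=S_2(\ell^2(\bb F_2))$. So $H^2(\ell^1(\bb F_2),S_2)$ contains the infinite dimensional space $H^2_b(\bb F_2,\ell^2(\bb F_2))$. By Theorem~\ref{thm7.1}, none of its nonzero classes has a representative that is bounded for the norm of $C^*_r(\bb F_2)$. More generally, Hochschild cohomology with Hilbert bimodule coefficients gives no analogue of the Monod--Shalom invariant for type ${\rm II}_1$ factors.
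\end{remark}

\begin{remark}\label{rem7.5}
The groups $H^n(\cl M,K(H))$, $n\ge2$, are not determined by Theorem~\ref{thm7.1}. Corollary~\ref{cor7.2} applies only to those cocycles whose values have a relatively weakly compact two-sided orbit.
\end{remark}

\end{document}
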